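\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\Esc}{\operatorname{Esc}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\fin}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{A necessary and sufficient condition for the transience of\\ critical random walks in random environment on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf\small Abstract}

Let $T$ be an infinite, locally finite tree carrying random conductances, such that the logarithms of the ratios of successive conductances are i.i.d., centred and of finite positive variance. We prove that the associated random walk is transient if and only if $T$ has positive capacity in the gauge $n^{-1/2}$. This closes, for all trees, the gap between the two criteria obtained by Pemantle and Peres in 1995. We also find the exact criterion for environments attracted to a stable law, where the energy is in general not quadratic, and for the once-reinforced random walk, critical parameter included.

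\medskip
\noindent Keywords: random walk in random environment, tree, capacity, branching process in random environment, once-reinforced random walk.

\section{Introduction}

A random walk in random environment (RWRE) on a tree $T$ is obtained by attaching independent copies of a real random variable $X$ to the edges. Each edge receives the conductance $e^{S}$, where $S$ is the sum of the variables along the path from the root. R. Lyons and R. Pemantle \cite{LP} proved that the walk is transient when ${\rm br}(T)\min_{0\le s\le 1}\E[e^{sX}]>1$ and recurrent when this product is less than $1$; here ${\rm br}(T)$ is the branching number. When $X$ is centred the minimum equals $1$, so that no tree of subexponential growth is covered by their theorem.

This critical situation was studied by R. Pemantle and Y. Peres \cite{PP}. For centred $X$ with finite positive variance, they proved that the walk is transient if $T$ has positive capacity in the gauge $n^{-1/2}$, and recurrent if $T$ has zero Hausdorff measure in this gauge. They also showed that $\sum n^{-1/2}|T_n|^{-1}=+\infty$ implies recurrence, provided that the sizes $|T_n|$ of the levels satisfy $\sum n^{-3/2}\ln|T_n|<+\infty$. The capacity condition is therefore necessary on spherically symmetric trees with this regularity property. Its necessity on a general tree has, to our knowledge, remained open.

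A similar gap exists for the once-reinforced random walk. A. Collevecchio, D. Kious and V. Sidoravicius \cite{CKS} identified its critical parameter as the branching-ruin number of the tree, but we know of no necessary and sufficient condition at the critical value.

In this paper we close both gaps. The starting point comes from critical branching processes in random environment. In the work of E. Le Page, M. Peign\'e and C. Pham \cite{LPP}, which follows \cite{GK} and \cite{AGKV} in this respect, the law of the environment is transformed by the harmonic function of the killed walk $(S_n)$. The series $\sum e^{-S_n}$ then converges, the critical process becomes supercritical, and these environments are shown to account for survival. Now the local times of the RWRE form a critical branching process in random environment along each ray of $T$ \cite{KKS}. We make the same change of measure along one random ray, and it produces a ray of finite resistance.

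Our main task is to prove that there is no other way for the walk to be transient. We use the fact that the local times form a Markov chain indexed by $T$ which is monotone on a totally ordered state space. Chebyshev's association inequality then bounds its survival probability by that of an independent percolation on the same tree. For heavy-tailed environments this bound may fail to be sharp, and we refine it by a renewal argument.

\section{Preliminaries, hypotheses and statements}

The tree $T$ is infinite and locally finite, with root $o$. We write $|v|$ for the level of a vertex $v$, $v^-$ for its parent and $T(v)$ for the subtree rooted at $v$. When $v$ is fixed, sums and products indexed by $w$ run over its children. We give the root an extra parent $o^-$, which has no effect on recurrence.

Let $\partial T$ be the set of rays $\xi=(\xi_0=o,\xi_1,\ldots)$, and let $|\xi\wedge\eta|$ be the last level at which two rays agree. A {\it unit flow} is a probability measure $\theta$ on $\partial T$, and $\theta(v)$ is the mass of the rays through $v$. For a positive non-decreasing sequence $K=(K_n)_{n\geq0}$ with limit $K_\infty$, set
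\[
I_K(\theta):=\iint K_{|\xi\wedge\eta|}\,\theta({\rm d}\xi)\theta({\rm d}\eta)
=K_0+\sum_{v\ne o}(K_{|v|}-K_{|v|-1})\,\theta(v)^2
\]
and $\Capa_K(T):=1/\inf_\theta I_K(\theta)$. When $K_n=(n+1)^s$ we write $I_s$ and $\Capa_s$; this is the capacity in the gauge $n^{-s}$. Thus $\Capa_s(T)>0$ means that $\sum_{v\neq o}|v|^{s-1}\theta(v)^2<+\infty$ for some unit flow.

Let $X_v$, $v\neq o$, be independent copies of $X$. Set $S_o=0$ and $S_v=S_{v^-}+X_v$, and give the edge $\{v^-,v\}$ the conductance $e^{S_v}$. The RWRE starts at $o$ and chooses each step with probability proportional to the conductance. The resistance of a ray is
\[
R(\xi):=\sum_{n\ge0}e^{-S_{\xi_n}}.
\]
We denote by $\Esc(T)$ the probability, averaged over the environment, that the walk never visits $o^-$.

Let $(S_n)_{n\geq0}$ be the random walk on $\mathbb R$ started at $0$ with steps distributed as $X$, and put
\[
\tau:=\min\{n\ge1: S_n<0\},\qquad \pi_n:=\P(\tau>n).
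\]
We work under one of the two following assumptions.

\medskip
\noindent{\bf Hypotheses}

\medskip
H1. {\it $\E[X]=0$ and $0<\E[X^2]<+\infty$. In this case we set $\rho:=1/2$.}

H2. {\it For some non-decreasing sequence $a_n>0$, the variables $S_n/a_n$ converge in law to a strictly stable variable $Y$ of index $\alpha\in\,]0,2[$, with $\rho:=\P(Y>0)\in\,]0,1[$.}

\medskip
Our main result is the following.

\begin{theo}\label{main}
Assume {\rm H1}. There exists $c\geq1$, depending only on the law of $X$, such that for every tree $T$,
\[
c^{-1}\Capa_{1/2}(T)\le \Esc(T)\le c\,\Capa_{1/2}(T).
\]
If $\Capa_{1/2}(T)>0$ then, almost surely, some ray has finite resistance and the RWRE is transient. If $\Capa_{1/2}(T)=0$ then, almost surely, the RWRE is recurrent and $\liminf_n S_{\xi_n}=-\infty$ for every ray $\xi$.
\end{theo}

Transience under positive capacity is due to \cite{PP}; the new part is the upper bound with its consequences. In particular, the walk is transient on the tree if and only if it is transient on one of its rays. On a spherically symmetric tree the criterion reads $\sum n^{-1/2}|T_n|^{-1}<+\infty$, with no regularity condition.

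Under H2 one might expect the criterion $\Capa_{1/\pi}(T)>0$. This is correct when $\rho>1/2$, but not in general. Set
\begin{equation}\label{Phi}
\chi(x):=x-1+e^{-x},\qquad
\Phi_n(t):=\pi_n\sum_{m\ge n}\frac1{m^2}\,\chi\Big(\frac t{\pi_m}\Big)\qquad(n\ge1).
\end{equation}

\begin{theo}\label{stable}
Assume {\rm H2}. If some unit flow $\theta$ satisfies
\begin{equation}\label{energy}
\sum_{v\ne o}\Phi_{|v|}(\theta(v))<+\infty,
\end{equation}
then, almost surely, some ray has finite resistance and the RWRE is transient. Otherwise the RWRE is almost surely recurrent.
\end{theo}

If $X$ is symmetric, or is itself strictly stable, then $\pi_n$ is of order $n^{\rho-1}$. For $t\le n^{\rho-1}$, the order of $\Phi_n(t)$ is then
\[
t^2n^{-\rho}\ \ \text{if }\rho>\tfrac12,\qquad
\frac{t^2}{\sqrt n}\ln\frac{e}{t\sqrt n}\ \ \text{if }\rho=\tfrac12,\qquad
t^{1/(1-\rho)}n^{\rho-1}\ \ \text{if }\rho<\tfrac12 .
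\]
On a spherically symmetric tree the uniform flow is optimal, by convexity. If $|T_n|$ is of order $\sqrt n\,\ln n\,(\ln\ln n)^2$, the RWRE is therefore transient under H1 and recurrent for every symmetric law satisfying H2, although $\pi_n$ is of order $n^{-1/2}$ in both cases. So the variance assumption cannot be removed from Theorem \ref{main}. We do not treat the part of the critical case of \cite{LP} in which ${\rm br}(T)>1$.

The {\it once-reinforced random walk} with parameter $\delta>0$ starts at $o$ and moves according to conductances equal to $\delta$ on the edges already crossed and to $1$ on the others. The edge $\{o^-,o\}$ counts as crossed, and $\Esc(T)$ is defined as before.

\begin{theo}\label{orrw}
For the once-reinforced random walk, there exists $c=c(\delta)$ such that $c^{-1}\Capa_\delta(T)\le\Esc(T)\le c\,\Capa_\delta(T)$ for every tree $T$. The walk is almost surely transient if $\Capa_\delta(T)>0$ and almost surely recurrent otherwise.
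\end{theo}

The recurrence statements start from a single comparison. Let $F_v$, $v\ne o$, be independent copies of a random non-decreasing map $F:[0,+\infty[\,\to[0,+\infty[$ with $F(0)=0$. Let $L_o>0$ be independent of them, and set $L_v:=F_v(L_{v^-})$. We call $(L_v)$ a {\it monotone chain} and say that it {\it survives} if $L_v>0$ for infinitely many $v$. We write $(L_n)_{n\geq0}$ for the chain along one ray and $p_n:=\P(L_n>0)$.

\begin{prop}\label{comparison}
For every tree $T$ and every monotone chain with $p_n>0$ for all $n$,
\[
\P(\text{the chain survives})\le 2\Capa_{1/p}(T).
\]
\end{prop}

The idea of comparing a dependent percolation with the independent one having the same marginals appears in \cite{PP}, where the tree is also replaced by a spherically symmetric one. Monotonicity allows us to keep the tree.

Section \ref{aux} gathers known facts and relates the walks to monotone chains. The change of measure is studied in section \ref{env}. Proposition \ref{comparison} and Theorems \ref{stable}, \ref{orrw} and \ref{main} are proved in sections \ref{pfcomp}, \ref{pfstable}, \ref{pforrw} and \ref{pfmain}. The last three sections are independent of each other.

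\medskip
\noindent{\bf Notations.} {\it The relation $f\preceq g$ means $f\le cg$ for a constant $c$ depending only on the law of $X$ (or on $\delta$), and never on the tree. The relation $f\asymp g$ means $f\preceq g\preceq f$.}

\section{Auxiliary results}\label{aux}

\subsection{On the fluctuations of random walks}

Let $\gamma_1<\gamma_2<\ldots$ be the strict descending ladder epochs of $(S_n)$, and let
$h(y):=1+\sum_{i\ge1}\P(S_{\gamma_i}\ge-y)$ for $y\ge0$. This function is non-decreasing, with $h(0)=1$ and $h(y)\preceq1+y$. The following facts are classical; see \cite[Chapters XII and XVII]{Feller}, \cite[Section 8.9]{BGT}, \cite[Lemma 2.1]{AGKV} and \cite{VW}.

\begin{lem}\label{fluct}
1. Under {\rm H1} or {\rm H2}, the walk oscillates and $\E[h(y+X);\,y+X\ge0]=h(y)$ for $y\ge0$. The sequence $(\pi_n)$ is regularly varying with index $\rho-1$, and
\begin{equation}\label{min}
\P\Big(\min_{k\le n}S_k\ge-y\Big)\preceq h(y)\,\pi_n\qquad(y\ge0,\ n\ge0).
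\end{equation}
Under {\rm H1}, we have $\pi_n\asymp(n+1)^{-1/2}$.

2. Under {\rm H2}, the functions $a_n$, $\P(|X|>y)$ and $h(y)$ are regularly varying with indices $1/\alpha$, $-\alpha$ and $\alpha(1-\rho)$. Moreover $h(a_n)\asymp1/\pi_n$ and
\begin{equation}\label{trunc}
\P(|X|>a_n)+\big|\E[X/a_n;\,|X|\le a_n]\big|+\E[(X/a_n)^2;\,|X|\le a_n]\preceq 1/n .
\end{equation}
If $\rho\le1/2$, then $Y$ has a heavy right tail and $\inf_n n\P(X>Ba_n)>0$ for every $B>0$.
\end{lem}

For the last assertion, recall that a law as in H2 without positive jumps has $\rho=1/\alpha>1/2$. We use Karamata's theorem freely; for instance, for $n\geq1$,
\begin{equation}\label{kar}
\E[\tau\wedge n]=\sum_{j<n}\pi_j\asymp n\pi_n,\qquad \sum_{j=1}^n\frac1{j\pi_j}\asymp\frac1{\pi_n}.
\end{equation}

\subsection{On independent percolation}

\begin{theo}\label{lyons}{\rm \cite{Lyons}}
Let $1=p_0\ge p_1\ge\ldots$ be positive numbers. Keep each edge $\{v^-,v\}$, $v\neq o$, independently with probability $p_{|v|}/p_{|v|-1}$. The probability that the component of $o$ is infinite lies between $\Capa_{1/p}(T)$ and $2\Capa_{1/p}(T)$.
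\end{theo}

\subsection{On the local times of the walks}

We use H. Rubin's construction \cite{Davis}, as in \cite{CKS}. To each $v\in T$ we attach two point processes on $]0,+\infty[$, called clocks: $N_v^+$ for the oriented edge $(v^-,v)$ and $N_v^-$ for $(v,v^-)$. The pairs $(N_v^+,N_v^-)$ are i.i.d. The walk leaves a vertex $u$ along an edge when the total time it has spent at $u$ reaches an atom of the clock of that edge. By the lack of memory of the exponential law, the sequence of visited vertices is

\begin{itemize}
\item the RWRE, if, given $X_v$, the clocks $N_v^+$ and $N_v^-$ are independent Poisson processes of rates $e^{X_v}$ and $1$ (with an extra copy $X_o$ of $X$, which plays no role);
\item the once-reinforced walk, if all the gaps of $N_v^+$ and $N^-_v$ are independent and exponential with rate $\delta$, except the first gap of $N_v^+$, which has rate $1$.
\end{itemize}

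Let $F_v(x)$ be the position of the $k^{\rm th}$ atom of $N_v^-$, where $k=N_v^+(]0,x])$, with $F_v(x)=0$ if $k=0$. Let $L_o$ be the first atom of $N_o^-$. This defines a monotone chain. For the RWRE, the variable $X_v$ is part of the randomness of $F_v$.

\begin{lem}\label{RK}
In both models, $\Esc(T)$ is the survival probability of this chain. The walk is almost surely transient if $\Esc(T)>0$ and almost surely recurrent otherwise.
\end{lem}

\pf The clocks are locally finite and have infinitely many atoms. If a vertex is visited infinitely often, the walk thus spends an infinite time there and visits all its neighbours infinitely often. So either all vertices are visited infinitely often, or none is.

Let $t_k$ be the $k^{\rm th}$ atom of $N_o^-$. Run the walk on the tree cut at level $n$, up to its $k^{\rm th}$ visit to $o^-$. The time spent at $o$ is $t_k$. For $v\ne o$, the edge $\{v^-,v\}$ has been crossed equally often in both directions, and the last visit to $v$, if any, ended with a jump to $v^-$. Hence the time spent at $v$ is the image under $F_v$ of the time spent at $v^-$. The walks on $T$ and on the cut tree agree until level $n$ is reached.

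Let $A(v,x)$ be the event that the chain on $T(v)$ started from the value $x$ survives. Letting $n\to+\infty$, we see that $o^-$ is visited fewer than $k$ times if and only if $A(o,t_k)$ occurs. The case $k=1$ is the first assertion.

The event of transience is thus $\bigcup_xA(o,x)$. Since the maps $F_v$ are finite, non-decreasing and unbounded, it equals $\bigcup_{|v|=n}\bigcup_xA(v,x)$ for every $n$. It is therefore a tail event. As $L_o$ is exponential, its probability is positive if and only if $\P(A(o,L_o))>0$. \fin

For the RWRE, set $R_n:=\sum_{k=0}^ne^{-S_k}$. Given the environment, the walk on a ray reaches level $n$ before $o^-$ with probability $1/R_n$. In that case the time $L_n$ is exponential. Its mean is then $e^{S_n}R_n$, because $\E[F_v(x)\mid X_v]=xe^{X_v}$. Consequently
\begin{equation}\label{lawL}
p_n=\E[1/R_n],\qquad \P(L_n\ge x)\ge e^{-1}\,\E[1/R_n;\ e^{S_n}\ge x]\quad(x>0).
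\end{equation}
By thinning the first Poisson clock, the chain on a ray started from $x$ is still positive after $n$ steps with probability
\begin{equation}\label{fromx}
\E\Big[1-\exp\Big(-x\Big/\sum_{k=1}^ne^{-S_k}\Big)\Big].
\end{equation}
Finally, under H1 or H2, inequality (\ref{min}) gives
\begin{equation}\label{pn}
p_n\le\E\big[e^{\min_{k\le n}S_k}\big]=\int_0^{+\infty}e^{-y}\,\P\Big(\min_{k\le n}S_k\ge-y\Big){\rm d}y\preceq\pi_n .
\end{equation}

\section{On the random environment}\label{env}

In this section, H1 or H2 holds and a unit flow $\theta$ is fixed. We make the change of measure of \cite[Section 4]{LPP} along a ray of law $\theta$. The formalism is that of spinal decompositions \cite{LyPP}, \cite{BK}.

\subsection{Construction of the probability measure $\hP$}

Under $\hP$, a ray $\xi$ is chosen with law $\theta$. Independently, $(S_n)$ is the Markov chain on $[0,+\infty[$ started at $0$ with transition kernel
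\[
\frac{h(z)}{h(y)}\,{\bf 1}_{(z\geq 0)}\,\P(y+X\in{\rm d}z),
\]
and we set $S_{\xi_n}:=S_n$. The variables $X_v$, $v\notin\xi$, are independent copies of $X$.

On the $\sigma$-field generated by the $X_v$, $|v|\le n$, the measure $\hP$ has density
\[
W_n:=\sum_{|v|=n}\theta(v)\,h(S_v)\,{\bf 1}_{(S_u\ge0\text{ for all }u\text{ between }o\text{ and }v)}
\]
with respect to $\P$. Hence $W_n$ converges $\hP$-a.s. to some $W\in\,]0,+\infty]$, and the law of the environment under $\hP$, restricted to $(W<+\infty)$, is $W\cdot\P$. For every non-negative function $G$ of the environment, it follows that
\begin{equation}\label{abs}
\E[G]\ge\hE[G/W].
\end{equation}
Let $\mathcal G$ be generated by $\xi$ and $(S_n)$. Since $h$ is harmonic,
\begin{equation}\label{Dn}
D_n:=\hE[W_n\mid\mathcal G]=\int h\big(S_{\min(n,|\xi\wedge\eta|)}\big)\,\theta({\rm d}\eta).
\end{equation}
We set $D:=\liminf_nD_n$.

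\subsection{Some properties of $\hP$}

The first assertion below is the counterpart of \cite[Lemma 4.2]{LPP}.

\begin{lem}\label{spine}
The quantity $\hE[R(\xi)]$ is finite and depends only on the law of $X$. Furthermore
\[
\Esc(T)\ge\E\Big[\sup_{\eta\in\partial T}\frac1{R(\eta)}\Big]\ge\hE\Big[\frac1{R(\xi)D}\Big].
\]
If $\hP(D<+\infty)>0$ then, $\P$-almost surely, some ray has finite resistance and the RWRE is transient.
\end{lem}

\pf By the duality lemma \cite[XII.2]{Feller}, the measure $U:=\sum_{n\ge0}\P(S_n\in\cdot\,,\tau>n)$ is the renewal measure of the weak ascending ladder heights. So $U([0,y])\preceq1+y$ and
\[
\hE[R(\xi)]=\int h(y)e^{-y}\,U({\rm d}y)<+\infty.
\]
Given the environment, the escape probability is the effective conductance between $o^-$ and infinity, which is at least $1/R(\eta)$ for every ray $\eta$. This is the first inequality. By (\ref{abs}), the middle term is at least $\hE[1/(R(\xi)W)]$. Fatou's lemma gives $\hE[W\mid\mathcal G]\le D$, so that $\hE[1/W\mid\mathcal G]\ge1/D$ by Jensen's inequality. This is the second inequality. Finally, the existence of a ray of finite resistance is a tail event. \fin

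We now estimate $h(S_n)$ under $\hP$. Put $h_n^*:=\max_{k\le n}h(S_k)$.

\begin{lem}\label{size}
1. Under {\rm H1}, we have $\hE[h(S_n)]\preceq\sqrt{n+1}$.

2. Under {\rm H2}, for $n\ge1$ and $t>0$,
\begin{equation}\label{hstar}
\hE[\min(1,th_n^*)]\preceq n\Phi_n(t)/t
\qquad\text{and}\qquad \E[1/R_n;\,\tau>n]\succeq\pi_n .
\end{equation}
\end{lem}

\pf Under H1, Wald's identity gives
\[
\hE[h(S_n)]=\E[h(S_n)^2;\tau>n]\preceq1+\E[S_{\tau\wedge n}^2]=1+\E[X^2]\,\E[\tau\wedge n]\preceq\sqrt{n+1}.
\]

Assume H2, let $m\ge n$, and let $\nu$ be the first time at which $S_k>a_m$. Fix a $C^2$ function $g:\mathbb R\to[0,1]$ equal to $0$ on $]-\infty,0]$ and to $1$ on $[1,+\infty[$. By Taylor's formula and (\ref{trunc}), $|\E[g(y+X/a_m)]-g(y)|\preceq1/m$ uniformly in $y$. Stopping $g(S_k/a_m)$ at time $\nu\wedge\tau\wedge n$ and using (\ref{kar}), we get
\[
\P(\nu\le n,\ \nu<\tau)\preceq n\pi_n/m.
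\]
Either $S_\nu\le2a_m$, or the step made at time $\nu$ exceeds both $a_m$ and $S_\nu/2$. Since the index of $h$ is smaller than $\alpha$, we have $\E[h(2X);X>a_m]\preceq h(a_m)/m$. Therefore
\begin{align}\label{tail}
\hP\Big(\max_{k\le n}S_k>a_m\Big)&=\E[h(S_\nu);\,\nu\le n,\ \nu<\tau]\notag\\
&\le h(2a_m)\,\P(\nu\le n,\ \nu<\tau)+\E[\tau\wedge n]\,\E[h(2X);X>a_m]
\preceq\frac{n\pi_n}{m\pi_m}.
\end{align}
We apply this bound with $m_i=2^in$. As $\chi(x)\asymp x\min(1,x)$,
\[
\hE[\min(1,th_n^*)]\preceq\sum_{i\ge0}\min\Big(1,\frac t{\pi_{m_i}}\Big)\frac{n\pi_n}{m_i\pi_{m_i}}
\asymp\frac{n\pi_n}t\sum_{i\geq 0}\frac{\chi(t/\pi_{m_i})}{m_i}\preceq\frac{n\Phi_n(t)}t .
\]
Taking for $m$ a large multiple of $n$ in (\ref{tail}) shows that the variables $\pi_nh(S_n)$ are tight under $\hP$. Since $R_n\le R(\xi)<+\infty$, we obtain $\E[1/R_n;\tau>n]=\hE[1/(R_nh(S_n))]\succeq\pi_n$. \fin

\section{Proof of Proposition \ref{comparison}}\label{pfcomp}

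We use Chebyshev's association inequality in the following form: if $Z$ is a real random variable and $f_1,\ldots,f_k$ are non-negative non-increasing functions, then
\begin{equation}\label{cheb}
\E\Big[\prod_if_i(Z)\Big]\ge\prod_i\E[f_i(Z)].
\end{equation}

Let $Pf(x):=\E[f(F(x))]$ and fix $N\geq1$. For $|v|\le N$, let $q_v^N(x)$ be the probability that the chain on $T(v)$ started from $x$ is positive at some vertex of level $N$. Then $q_v^N={\bf 1}_{]0,+\infty[}$ when $|v|=N$, and
\begin{equation}\label{rec}
q_v^N=1-\prod_w\big(1-Pq_w^N\big)\qquad\text{when }|v|<N.
\end{equation}
The functions $q^N_v$ and $Pq^N_v$ are non-decreasing and vanish at $0$.

Set $y_v:=\E[q_v^N(L_v)\mid L_v>0]$. If $|v|=n<N$ and $w$ is a child of $v$, then
\[
\E[Pq_w^N(L_v)\mid L_v>0]=\frac{\E[q_w^N(L_w)]}{p_n}=\frac{p_{n+1}}{p_n}\,y_w .
\]
We apply (\ref{cheb}) to the law of $L_v$ conditioned on $(L_v>0)$ and obtain
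\[
y_v\le1-\prod_w\Big(1-\frac{p_{n+1}}{p_n}\,y_w\Big).
\]
In the percolation of Theorem \ref{lyons}, the probabilities that $v$ is joined to level $N$ inside $T(v)$ satisfy the same relation with equality. Both families equal $1$ at level $N$, and the right-hand side is non-decreasing in each $y_w$. By backward induction, $y_o$ is at most the probability that $o$ is joined to level $N$. We let $N\to+\infty$ and apply Theorem \ref{lyons}. \fin

\section{Proof of Theorem \ref{stable}}\label{pfstable}

\subsection{The condition is sufficient}

Let $\theta$ satisfy (\ref{energy}) and set $E_n:=\sum_{|v|=n}\Phi_n(\theta(v))$. The function $\Phi_n$ is convex and vanishes at $0$, hence it is superadditive, and $\Phi_{n+1}\le\Phi_n$. So $(E_n)$ is non-increasing, and $\sum_j2^jE_{2^j}<+\infty$ by Cauchy's condensation test. By (\ref{Dn}),
\[
D\le1+\sum_{j\ge0}\theta(\xi_{2^j})\,h^*_{2^{j+1}}.
\]
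Since $\xi$ and $(S_n)$ are independent under $\hP$, inequality (\ref{hstar}) yields
\[
\sum_{j\geq0}\hE\Big[\min\big(1,\theta(\xi_{2^j})h^*_{2^{j+1}}\big)\Big]
\preceq\sum_{j\geq0}2^j\sum_{|v|=2^j}\Phi_{2^{j+1}}(\theta(v))\le\sum_{j\geq0}2^jE_{2^j}<+\infty.
\]
Thus $D<+\infty$ $\hP$-a.s., and Lemma \ref{spine} applies.

\subsection{The condition is necessary}

By Lemma \ref{RK}, it suffices to construct a flow satisfying (\ref{energy}) when $\Esc(T)>0$.

Suppose first that $\rho>1/2$. Proposition \ref{comparison} and (\ref{pn}) provide a unit flow with $I_{1/\pi}(\theta)<+\infty$. By (\ref{kar}), this flow satisfies $\sum_{v\neq o}\theta(v)^2/(|v|\pi_{|v|})<+\infty$. Since $\chi(x)\le x^2$, we have $\Phi_n(t)\preceq t^2/(n\pi_n)$, and (\ref{energy}) follows.

From now on $\rho\le1/2$. Consider the monotone chain of the RWRE. With the notations of section \ref{pfcomp}, set
\[
q_v:=\lim_{N\to+\infty} q_v^N,\qquad Q_v:=\E[q_v(L_v)],\qquad b_v:=\int_0^{+\infty}q_v(x)e^{-x}{\rm d}x .
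\]
The functions $q_v$ satisfy (\ref{rec}). We have $Q_o=\Esc(T)$ and $Q_v\le p_{|v|}\preceq\pi_{|v|}$. We shall bound from below the quantity
\[
d_v:=\sum_wQ_w-Q_v\geq 0,
\]
and then build the flow from the numbers $Q_v$.

Fix $B$ so large that, for every $m\ge1$,
\begin{equation}\label{B}
\P\Big(\max_{k\le m+1}|S_k|\le Ba_m/2\Big)\ge\frac34\qquad\text{and}\qquad e^{Ba_m/2}\ge2(m+1),
\end{equation}
and set $x_m:=e^{Ba_m}$. By (\ref{fromx}), the chain on a ray started from $x\ge x_m$ is positive after $m+1$ steps with probability at least $\frac34(1-e^{-2})>\frac12$.

\medskip
\noindent{\bf Step 1.} {\it For every $v$, we have $Q_v\le b_v\le\sum_wb_w$.}

We check that $Pq_v^N\le q_v^N$ by backward induction. This is clear at level $N$. If it holds for the children of $v$, then $P^2q_w^N\le Pq_w^N$, and (\ref{cheb}) applied to the variable $F(x)$ gives
\[
Pq_v^N\le1-\prod_w(1-P^2q_w^N)\le1-\prod_w(1-Pq_w^N)=q_v^N .
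\]
Hence $Pq_v\le q_v$. As $L_o$ is exponential with mean $1$, we get $Q_v=\E[P^{|v|}q_v(L_o)]\le b_v$. Moreover $q_v\le\sum_wPq_w\le\sum_wq_w$, which gives the second inequality.

\medskip
\noindent{\bf Step 2.} {\it There exists $c_0\in\,]0,1]$ such that, for every vertex $w$, every $m\ge1$ and $x\ge x_m$,}
\begin{equation}\label{growth}
Pq_w(x)\ge c_0\big(1-e^{-b_w/\pi_m}\big).
\end{equation}

We may assume $b_w>0$. Let us view the chain as a population. A particle at $u$ has an exponential lifetime $\ell$ of mean $1$ and begets, at each child $u'$ of $u$, a Poisson number of particles with mean $\ell e^{X_{u'}}$. The value $L_u$ is the sum of the lifetimes at $u$. Thus $b_u$ is the probability that a single particle at $u$ has infinite progeny. The quantity $f:=Pq_w(x)$ is the survival probability of the population on $T(w)$ started from a Poisson number of particles with mean $xe^{X_w}$.

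We mark particles from $w$ onwards. Descendants of marked particles are marked. When a vertex carries particles but none of them has inherited a mark, we call this vertex a {\it restart} and mark its first particle. Let $\Sigma$ be the sum of the $b_u$ over all restarts $u$. We claim that
\begin{equation}\label{hazard}
\E\big[e^{\Sigma};\ \text{extinction}\big]\le1 .
\end{equation}
Fix $N$ and replace extinction by the event that level $N$ carries no particle. We prove the resulting inequality for the population on $T(u)$ started from any number $z\ge1$ of particles, by backward induction on $|u|$. When $|u|=N$, the expectation vanishes.

When $|u|<N$, explore the vertices reached by the progeny of the particle marked at $u$, and reveal the numbers of particles at these vertices and at their children. This progeny must be finite, an event of probability $1-b_u$. The next restarts are the unreached children which carry particles. Given the exploration, the populations issued from them evolve independently, in environments which have not been examined. By the induction hypothesis, the expectation is at most $(1-b_u)e^{b_u}\le1$. Letting $N\to+\infty$ proves (\ref{hazard}).

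For $\lambda>0$, inequality (\ref{hazard}) gives $1\ge1-f+(e^\lambda-1)(\P(\Sigma\ge\lambda)-f)$, that is
\begin{equation}\label{flambda}
f\ge(1-e^{-\lambda})\,\P(\Sigma\ge\lambda).
\end{equation}

It remains to show that $\Sigma$ is large. Put the mass $b_w$ at $w$ and share the mass of each vertex among its children $u$ in proportion to $b_u$. By Step 1, this defines a measure $\varphi$ on the rays of $T(w)$, of total mass $b_w$, with $\varphi(u)\le b_u$ for all $u$. If $J(\xi)$ is the number of restarts on the ray $\xi$, then
\[
\Sigma\ge\int J(\xi)\,\varphi({\rm d}\xi).
\]
Fix a ray $\xi$. Let $\zeta_i$ be the number of vertices of $\xi$ occupied by the family marked at its $i^{\rm th}$ restart. By the Markov property, and after completion by independent copies for $i>J(\xi)$, the $\zeta_i$ are i.i.d. with $\P(\zeta_1>j)=p_j$. The first empty vertex of $\xi$ is at distance $\zeta_1+\ldots+\zeta_{J(\xi)}$ from $w$. Since $x\geq x_m$, this distance exceeds $m$ with probability at least $1/2$. Hence, for every integer $k\geq0$,
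\[
\P(J(\xi)\le k)\le\frac12+\P(\zeta_1+\ldots+\zeta_k>m)\le\frac12+\frac km\,\E[\zeta_1\wedge m].
\]
By (\ref{pn}) and (\ref{kar}), $\E[\zeta_1\wedge m]\preceq m\pi_m$. So $\P(J(\xi)\ge c/\pi_m)\ge1/4$ for some constant $c\in\,]0,1]$.

The $\varphi$-proportion of rays with $J(\xi)\ge c/\pi_m$ thus has mean at least $1/4$, and it is at least $1/8$ with probability at least $1/8$. We take $\lambda=cb_w/(8\pi_m)$ in (\ref{flambda}), and (\ref{growth}) follows by concavity of $1-e^{-s}$.

\medskip
\noindent{\bf Step 3.} {\it For $m\ge n\ge1$, we have $\P(L_n\ge x_m)\succeq n\pi_n/m$.}

For $1\le j\le n$, consider the event
\[
A_j:=\Big(\tau>j-1,\quad S_j-S_{j-1}>2Ba_m,\quad \max_{j\le k\le n}|S_k-S_j|\le Ba_m/2\Big).
\]
On $A_j$, the last step larger than $2Ba_m$ up to time $n$ occurs at time $j$, so these events are disjoint. On $A_j$ we also have $S_k\ge Ba_m$ for $j\le k\le n$, hence $R_n\le R_{j-1}+1\le2R_{j-1}$. By (\ref{lawL}), (\ref{B}), (\ref{hstar}) and Lemma \ref{fluct},
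\[
\P(L_n\ge x_m)\succeq\P(X>2Ba_m)\sum_{j=0}^{n-1}\E[1/R_j;\,\tau>j]\succeq\frac{n\pi_n}m .
\]

\medskip
\noindent{\bf Step 4.} {\it A lower bound for $d_v$.}

Set $\Psi_0:=0$ and, for $n\geq1$,
\[
\Psi_n(t):=\sum_{j=1}^n\Phi_j(t)=\sum_{m\ge1}\omega_{n,m}\,\chi(t/\pi_m),
\qquad \omega_{n,m}:=\frac1{m^2}\sum_{j=1}^{m\wedge n}\pi_j\asymp\frac{(m\wedge n)\,\pi_{m\wedge n}}{m^2}.
\]
Let $|v|=n\ge1$ and $\overline Q:=\sum_wQ_w$. We prove that
\begin{equation}\label{loss}
\overline Q\le2Q_v\quad\Longrightarrow\quad \Psi_n(\overline Q)-\sum_w\Psi_n(Q_w)\preceq d_v .
\end{equation}
Note that the assumption implies $\overline Q\le C_0\pi_n$ for some constant $C_0$.

For a family $g=(g_w)$ in $[0,1]$, let $\Lambda(g):=\sum_wg_w-1+\prod_w(1-g_w)$. This is $\E[(Z-1)^+]$, where $Z$ counts the successes in independent trials with parameters $g_w$. Thus $\Lambda$ is non-decreasing in each variable. Moreover $\Lambda(c_0g)\ge c_0^2\Lambda(g)$: keep each success with probability $c_0$, and count the other kept successes only when the first one is kept. For $s>0$, set
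\begin{equation}\label{Delta}
\Delta(s):=\Lambda\big((1-e^{-sQ_w})_w\big)=\chi(s\overline Q)-\sum_w\chi(sQ_w)=s^2\int_0^{\overline Q}e^{-su}\kappa(u)\,{\rm d}u,
\end{equation}
where $\kappa(u):=(\overline Q-u)^+-\sum_w(Q_w-u)^+\ge0$. The function $\Delta$ is non-decreasing.

By (\ref{rec}), $d_v=\E\big[\Lambda\big((Pq_w(L_v))_w\big)\big]$. By Steps 1 and 2, the variable under the expectation is at least $c_0^2\Delta(1/\pi_m)$ on the event $(L_v\ge x_m)$. Step 3 and a summation by parts give
\[
d_v\succeq n\pi_n\sum_{m\ge n}\frac{\Delta(1/\pi_m)}{m(m+1)}\asymp\sum_{m\ge n}\omega_{n,m}\Delta(1/\pi_m).
\]
In particular $d_v\succeq\pi_n\Delta(1/\pi_n)$. For $m<n$, formula (\ref{Delta}) shows that $\Delta(1/\pi_m)\le e^{C_0}(\pi_n/\pi_m)^2\Delta(1/\pi_n)$. Hence, by (\ref{kar}),
\[
\sum_{m<n}\omega_{n,m}\Delta(1/\pi_m)\preceq\pi_n^2\,\Delta(1/\pi_n)\sum_{1\le m<n}\frac1{m\pi_m}\preceq d_v .
\]
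Adding the two bounds proves (\ref{loss}).

\medskip
\noindent{\bf Step 5.} {\it For $n\geq1$, $0<t\le C_0\pi_n$ and $0<r\le1$,}
\begin{equation}\label{scal}
\Psi_n(t)\preceq t\,(t/\pi_n)^\rho\qquad\text{\it and}\qquad\Psi_n''(rt)\preceq r^{\rho-1}\Psi_n''(t).
\end{equation}

The sequence $m^{-2}\pi_m^{-1-\rho}$ is regularly varying with index $-1-\rho^2$. So, for $M\ge n$,
\begin{equation}\label{tailsum}
\sum_{m>M}\omega_{n,m}\pi_m^{-1-\rho}\preceq\frac{n\pi_n}M\,\pi_M^{-1-\rho}.
\end{equation}
We also have $\sum_{m\le n}\omega_{n,m}\pi_m^{-1-\rho}\asymp\sum_{m\le n}\pi_m^{-\rho}/m\preceq\pi_n^{-\rho}$. The first bound follows, since $\chi(x)\le x^{1+\rho}$.

Next, $\Psi_n''(t)=\sum_m\omega_{n,m}\pi_m^{-2}e^{-t/\pi_m}$. Let $M\ge n$ be the largest integer with $t\le C_0\pi_M$, so that $\pi_M\asymp t$. The terms $m\le M$ contribute at most $e^{C_0}\Psi_n''(t)$ to $\Psi_n''(rt)$. By (\ref{tailsum}) and the inequality $e^{-x}\le x^{\rho-1}$, the contribution of the terms $m>M$ is $\preceq r^{\rho-1}n\pi_n/(M\pi_M^2)$. Finally, the terms $M<m\le2M$ show that $\Psi_n''(t)\succeq n\pi_n/(M\pi_M^2)$.

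\medskip
\noindent{\bf Step 6.} {\it Conclusion.}

We consider only the vertices with $Q_v>0$; the flow will vanish elsewhere. Set $r_o:=1$ and give to all the children $w$ of $v$ the common value
\[
r_w=r_v^+:=r_v\,Q_v/\overline Q\le r_v,
\]
where $\overline Q=\sum_wQ_w$ as above. Then $\theta(v):=r_vQ_v$ satisfies $\theta(v)=r_v^+\overline Q=\sum_w\theta(w)$. It is a flow of total mass $Q_o>0$. We claim that, for $|v|=n\ge1$,
\begin{equation}\label{tele}
\Gamma_v:=\Psi_n(\theta(v))-\sum_w\Psi_n(\theta(w))\preceq\theta(v)\big(r_v^\rho-(r_v^+)^\rho\big)=\theta(v)r_v^\rho-\sum_w\theta(w)r_w^\rho .
\end{equation}
If $\overline Q>2Q_v$, then $r_v^+<r_v/2$, while $\Gamma_v\le\Psi_n(\theta(v))\preceq\theta(v)r_v^\rho$ by (\ref{scal}). So (\ref{tele}) holds in this case.

If $\overline Q\le2Q_v$, we write $r=r_v^+$ and use (\ref{Delta}), (\ref{scal}) and (\ref{loss}):
\[
\Gamma_v=r^2\int_0^{\overline Q}\Psi_n''(ru)\kappa(u){\rm d}u
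\preceq r^{1+\rho}\int_0^{\overline Q}\Psi_n''(u)\kappa(u){\rm d}u
\preceq r^{1+\rho}d_v=\theta(v)\,r^\rho\Big(1-\frac r{r_v}\Big).
\]
Since $1-x\le(1-x^\rho)/\rho$ on $[0,1]$, inequality (\ref{tele}) holds again.

As $\Phi_n=\Psi_n-\Psi_{n-1}$, we have for every $N\geq1$
\[
\sum_{1\le|v|\le N}\Phi_{|v|}(\theta(v))=\sum_{|v|=N}\Psi_N(\theta(v))+\sum_{1\le|v|<N}\Gamma_v .
\]
The first sum on the right is $\preceq Q_o$ by (\ref{scal}). So is the second, because the bound (\ref{tele}) telescopes. Finally $\chi(\lambda x)\le\lambda^2\chi(x)$ for $\lambda\ge1$, so the unit flow $\theta/Q_o$ satisfies (\ref{energy}). \fin

\section{Proof of Theorem \ref{orrw}}\label{pforrw}

When the once-reinforced walk on a ray first reaches level $n$, the $n+1$ edges behind it have conductance $\delta$ and the next one has conductance $1$. Therefore
\[
p_n=\prod_{k=1}^n\frac k{k+\delta}\asymp(n+1)^{-\delta},
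\]
and, given $(L_n>0)$, the time $L_n$ is exponential with mean $(n+1)/\delta$. Lemma \ref{RK} and Proposition \ref{comparison} give $\Esc(T)\preceq\Capa_\delta(T)$.

The lower bound follows the quasi-independence argument of \cite{CKS}. Let $s_k:=P^k{\bf 1}_{]0,+\infty[}$, a non-decreasing function. Let $L'$ and $L''$ be independent, with the law of $L_{2n+1}$ given $(L_{2n+1}>0)$. Their minimum has the law of $L_n$ given $(L_n>0)$. If $u$ and $u'$ are at level $N=n+k$ and their last common ancestor is at level $n$, then
\begin{align*}
\P(L_u>0,L_{u'}>0)&=p_n\,\E\big[s_k(\min(L',L''))^2\big]\le p_n\,\E[s_k(L')]\,\E[s_k(L'')]\\
&=p_n\Big(\frac{p_{2n+1+k}}{p_{2n+1}}\Big)^2\preceq(n+1)^\delta p_N^2 .
\end{align*}
For a unit flow $\theta$, the variable $p_N^{-1}\sum_{|u|=N}\theta(u){\bf 1}_{(L_u>0)}$ has mean $1$ and second moment $\preceq I_\delta(\theta)$. By the Cauchy--Schwarz inequality, it is positive with probability $\succeq1/I_\delta(\theta)$. Letting $N\to+\infty$ gives $\Esc(T)\succeq\Capa_\delta(T)$. Lemma \ref{RK} completes the proof. \fin

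\section{Proof of Theorem \ref{main}}\label{pfmain}

By (\ref{pn}), $1/p_n\succeq\sqrt{n+1}$, so that $I_{1/p}(\theta)\succeq I_{1/2}(\theta)$ for every unit flow. Lemma \ref{RK} and Proposition \ref{comparison} yield
\[
\Esc(T)\le2\Capa_{1/p}(T)\preceq\Capa_{1/2}(T).
\]

Conversely, let $\theta$ be a unit flow with $I_{1/2}(\theta)<+\infty$. By (\ref{Dn}), Lemma \ref{size} and Fatou's lemma, $\hE[D]\preceq I_{1/2}(\theta)$. The function $(x,y)\mapsto1/(xy)$ is convex on $]0,+\infty[^2$, so Lemma \ref{spine} gives
\[
\Esc(T)\ge\frac1{\hE[R(\xi)]\;\hE[D]}\succeq\frac1{I_{1/2}(\theta)} .
\]
This proves the lower bound. The same lemma shows that, almost surely, some ray has finite resistance and the RWRE is transient.

Assume now that $\Capa_{1/2}(T)=0$. Then $\Esc(T)=0$, and the walk is almost surely recurrent by Lemma \ref{RK}. For an integer $y\ge0$, consider the monotone chain defined by
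\[
L_o=e^y,\qquad F_v(x)=xe^{X_v}\,{\bf 1}_{(xe^{X_v}\ge1)} .
\]
It survives if and only if $S_{\xi_n}\ge-y$ for all $n$ along some ray $\xi$. By (\ref{min}), it satisfies $0<p_n\preceq h(y)(n+1)^{-1/2}$. Proposition \ref{comparison} shows that its survival probability is $0$. Since $y$ is arbitrary, almost surely $\liminf_nS_{\xi_n}=-\infty$ on every ray. \fin

\end{document}
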